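\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}

\begin{document}

\title{Asymptotic behavior of the length of higher local cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
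Let $(R,\mm)$ be a Noetherian local ring of dimension $d$ containing $\QQ$, and let $I$ be an ideal. We prove that
$$\lim_{n\to\infty}\frac{\lambda(H^i_\mm(R/I^n))}{n^d}$$
exists and is finite, provided that $H^j_\mm(R/I^n)$ has finite length for $j\le i$ and $n\gg0$. Such a theorem was known for $i=0$. Our method also shows that the asymptotic cohomological functions of a line bundle are limits in characteristic zero. Neither hypothesis can be dropped, even for homogeneous ideals in polynomial rings. The sequence can oscillate in every positive characteristic. It can tend to infinity over $\CC$ if only the $i$-th module has finite length, which answers a question of Dao and Monta\~no.
\end{abstract}
\maketitle

\section*{Introduction}

Let $(R,\mm)$ be a Noetherian local ring of dimension $d$, or a polynomial ring in $d$ variables with its graded maximal ideal. Let $I$ be an ideal, homogeneous in the second case. The second case reduces to the first by localizing at $\mm$. Our subject is the growth of the length $\lambda(H^i_\mm(R/I^n))$.

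For $i=0$, Cutkosky, H\`a, Srinivasan and Theodorescu \cite{CHST} proved that $\lambda(H^0_\mm(R/I^n))/n^d$ converges when $R$ is a polynomial ring of characteristic zero, and that the limit can be irrational. Convergence was extended to analytically unramified rings by Cutkosky \cite{C1}, then further by Landsittel \cite{La}, and recently to all Noetherian local rings by Cutkosky \cite{C2}.

Much less is known for $i>0$. Assuming that the lengths are finite, Dao and Monta\~no \cite[Question 1.1]{DM1} asked whether $\lambda(H^i_\mm(R/I^n))/n^d$ is bounded, and when it converges. In polynomial rings they proved boundedness for monomial ideals and for ideals defining local complete intersections in projective space, and convergence for certain monomial ideals. Kenkel \cite{Ke} computed the limit for some determinantal ideals. Our main result is the following.

\begin{theorem}\label{main}
Let $(R,\mm)$ be a Noetherian local ring of dimension $d$ containing $\QQ$, let $I$ be an ideal, and let $i\ge0$. Suppose that
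\begin{equation}\label{fin}
\lambda(H^j_\mm(R/I^n))<\infty\quad\text{for all $j\le i$ and all $n\gg0$.}\tag{$F_i$}
\end{equation}
Then $\lim_{n\to\infty}\lambda(H^i_\mm(R/I^n))/n^d$ exists and is finite.
\end{theorem}

Condition $(F_0)$ always holds, so the case $i=0$ contains the main theorem of \cite{CHST}. If $I$ defines a smooth projective variety, then \eqref{fin} holds for every $i<\dim R/I$. The boundedness in Theorem \ref{main} needs no assumption on the characteristic.

\begin{theorem}\label{bounded}
Let $(R,\mm)$ be any Noetherian local ring of dimension $d$, and let $I$ be an ideal satisfying \eqref{fin}. There is an integer $c$ such that $\mm^{cn}H^j_\mm(R/I^n)=0$ for $j\le i$ and $n\gg0$. Moreover $\lambda(H^i_\mm(R/I^n))=O(n^d)$.
\end{theorem}

For $i=0$ the linear bound is due to Swanson \cite{S}. For $i>0$, see \cite{DM2} for linear bounds on the lowest degrees in the graded local complete intersection case, and for polynomial bounds in general.

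Theorem \ref{bounded} allows us to replace local cohomology by Koszul homology. We then prove a graded limit theorem for Koszul homology (Theorem \ref{koszul}), which has two further consequences.

\begin{theorem}\label{naive}
Let $(R,\mm)$ be a Noetherian local ring of dimension $d$ containing $\QQ$, and let $z_1,\dots,z_N$ generate an $\mm$-primary ideal. Then $\lambda(H_j(z_1^n,\dots,z_N^n;R))/n^d$ converges for every $j$.
\end{theorem}

\begin{theorem}\label{linebundle}
Let $X$ be a projective scheme of dimension $d$ over a field of characteristic zero, $\FF$ a coherent sheaf and $\LL$ a line bundle on $X$. Then $h^i(X,\FF\otimes\LL^n)/n^d$ converges for every $i$.
\end{theorem}

The case $j=0$ of Theorem \ref{naive} gives the existence of the ``naive'' Hilbert--Kunz limit considered by Brenner, Li and Miller \cite{BLM}. Theorem \ref{linebundle} says that the upper limits defining K\"uronya's asymptotic cohomological functions \cite{Ku} are limits. Li \cite{Li} recently proved this for $i=0$ and $\FF=\OO_X$ on all proper schemes, reduced the case $i>0$ to reduced schemes, and recorded that it was open for projective varieties.

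These theorems are proved in Section 1. Over a polynomial ring, reduction modulo $p$ bounds the $pn$-th term of our sequence by the $n$-th term, up to a small error, for all large primes $p$. Convergence follows because the ratio of consecutive primes tends to $1$. We pass to power series by truncation, and to singular rings by a Taylor expansion along a thickening whose order is a small multiple of $n$. Reduction modulo all large primes was used by Totaro \cite{T} to prove vanishing of cohomology for powers of a line bundle. Our step from domains to modules is an analogue of the associativity formulas in \cite{C2,Li}.

Section 2 shows that both hypotheses of Theorem \ref{main} are needed.

\begin{theorem}\label{charp}
Let $k$ be a field of characteristic $p>0$, let $R=k[z_1,z_2,q_1,q_2,q_3]$, and let
$$I=(z_1,q_1)(z_2,q_2)(z_1+z_2,q_3).$$
Then $(F_1)$ holds, but $\lambda(H^1_\mm(R/I^n))/n^5$ does not converge.
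\end{theorem}

\begin{theorem}\label{unbounded}
For each $d\ge9$ there is a homogeneous ideal $I$ of $R=\CC[x_1,\dots,x_d]$ such that $H^{d-3}_\mm(R/I^n)$ has finite length for all $n$, and
$$\lambda(H^{d-3}_\mm(R/I^n))\ge\varepsilon n^{2d-8}$$
for some $\varepsilon>0$ and all $n\gg0$. In particular $\lambda(H^{d-3}_\mm(R/I^n))/n^d\to\infty$.
\end{theorem}

Theorem \ref{unbounded} gives a negative answer to \cite[Question 1.1(2)]{DM1}. Theorem \ref{charp} implies that Theorem \ref{linebundle} also fails in every positive characteristic. We do not decide whether Theorem \ref{main} holds for domains of mixed characteristic.

\section{The existence theorems}

We begin with notation and three lemmas on Koszul homology. For a sequence $z=z_1,\dots,z_r$, let $K(z;M)$ be the Koszul complex, with basis elements $e_A$ for $A\subset\{1,\dots,r\}$. Let $H_j(z;M)$ be its homology, and put $h(z;M)=\sum_j\lambda(H_j(z;M))$. We write $z^n$ for the sequence $z_1^n,\dots,z_r^n$.

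\begin{lemma}\label{size}
Let $M$ be a finitely generated module of dimension $\le D$ over a Noetherian local ring, and let $z_1,\dots,z_r$ be elements of the maximal ideal with $\lambda(M/zM)<\infty$. Then $h(z^n;M)=O(n^D)$.
\end{lemma}

\begin{proof}
Adjoining an element to a sequence at most doubles $h$, and exactly doubles it if the element lies in the ideal of the sequence. Also $h(\dots,ww';M)\le h(\dots,w;M)+h(\dots,w';M)$. Choose a system of parameters $t$ for $M$ inside $(z)$. Then $(t^{rn})\subset(z^n)$, and so
$$h(z^n;M)\le h(z^n,t^{rn};M)\le2^rh(t^{rn};M)\le2^r(rn)^Dh(t;M).\qedhere$$
\end{proof}

Let $k$ be a field of characteristic zero, and let $S=k[[x]][y]$, where $x$ and $y$ are finite, possibly empty, sets of variables. Denote all the variables together by $v=v_1,\dots,v_N$. Grade $S$ by $\ZZ^s$, giving the $x$'s degree $0$ and the $y$'s arbitrary degrees. Put
$$\nn=(v),\qquad\Lambda_n=S/(v^n).$$
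Modules over $S$ will be finitely generated and graded, and their Krull dimension is always measured at $\nn$.

A \emph{weight} is a bounded Lipschitz function $\psi:\RR^s\to[0,\infty)$. Given a weight and a finite dimensional graded vector space $V$, set
$$\|V\|_n=\sum_{\gamma\in\ZZ^s}\psi(\gamma/n)\dim_kV_\gamma .$$
This is additive on degree preserving exact sequences. We will use two elementary facts repeatedly.
\begin{itemize}
\item Shifting the grading by $\gamma$ changes $\|V\|_n$ by $O(|\gamma|\dim_k V/n)$.
\item Suppose a degree preserving map of finite dimensional complexes has kernel and cokernel of total dimension $\le\rho$. Then the values of $\|H_j\|_n$ on the two complexes differ by $O(\rho)$.
\end{itemize}

\begin{lemma}\label{regular}
Let $f_1,\dots,f_r,c$ be nonzero homogeneous elements of $S$. Let $a_1,\dots,a_r,b$ be functions of $n$ with positive integer values, such that the $a_l/n$ and $b/n$ tend to positive rational numbers. Put $V_j=H_j(f_1^{a_1},\dots,f_r^{a_r};\Lambda_n)$. Then $\|V_j\|_n/n^N$ and $\|c^bV_j\|_n/n^N$ converge, for every $j$ and every weight.
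\end{lemma}

\begin{proof}
Write $f^a$ for the sequence $f_1^{a_1},\dots,f_r^{a_r}$. Put $\alpha=\lim a(n)/n\in\QQ^r$ and $\Phi(n,a)=\|H_j(f^a;\Lambda_n)\|_n/n^N$.

For a fixed nonzero homogeneous $w$, the kernel and cokernel of $w^m$ on $\Lambda_n$ have the same dimension. By Lemma \ref{size}, this dimension is
\begin{equation}\label{coker}
\dim_k\Lambda_n/w^m\Lambda_n\le m\dim_k\Lambda_n/w\Lambda_n=O(mn^{N-1}).
\end{equation}
For $a'\ge a$ there is a chain map $K(f^{a'};\Lambda_n)\to K(f^a;\Lambda_n)$ given by $e_A\mapsto\prod_{l\in A}f_l^{a'_l-a_l}e_A$. For $n'\ge n$ there is a surjection $\Lambda_{n'}\to\Lambda_n$. All degrees occurring in these complexes are $O(n)$. From these maps and \eqref{coker} we get, as $n\to\infty$,
\begin{equation}\label{cont}
\Phi(n,a)-\Phi(n',a')\to0\quad\text{if } n'/n\to1,\ a/n\to\alpha,\ a'/n'\to\alpha .
\end{equation}

\emph{Step 1: $\Phi(n,a(n))$ converges if the $f_l$ are polynomials.}
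Let $\mathcal A\subset k$ be a finitely generated $\ZZ$-algebra containing their coefficients. For a point of $\spec\mathcal A$ with residue field $\kappa$, define $\Phi_\kappa$ in the same way over $\kappa[v]$. In each degree, $K(f^a;\mathcal A[v]/(v^n))$ is a complex of finite free $\mathcal A$-modules. Hence $\Phi\le\Phi_\kappa$ everywhere, and for fixed $(n,a)$ equality holds on a dense open subset of $\spec\mathcal A$.

Fix $n$ with $\alpha n\in\ZZ^r$. For every large prime $p$, the open set belonging to $(n,\alpha n)$ contains a point with $\operatorname{char}\kappa=p$. The Frobenius map of $\kappa[v]$ is flat, and base change along it carries $K(v^n,f^{\alpha n};\kappa[v])$ to $K(v^{pn},f^{\alpha pn};\kappa[v])$. It carries a copy of $\kappa$ in degree $\gamma$ to a copy of $\kappa[v]/(v^p)$, which has dimension $p^N$ and lies in degrees $p\gamma+O(p)$. The homology of the first complex has dimension at most $2^rn^N$. Therefore
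$$\Phi(pn,\alpha pn)\le\Phi_\kappa(pn,\alpha pn)\le\Phi_\kappa(n,\alpha n)+C/n=\Phi(n,\alpha n)+C/n,$$
with $C$ independent of $n$ and $p$.

By the prime number theorem, as $n'\to\infty$ we can choose primes $p$ with $pn/n'\to1$. So \eqref{cont} gives
$$\limsup_{n'\to\infty}\Phi(n',a(n'))\le\Phi(n,\alpha n)+C/n .$$
By \eqref{cont} again, the lower limit of the right side is $\liminf_n\Phi(n,a(n))$. This proves convergence.

\emph{Step 2: $\Phi(n,a(n))$ converges in general.}
Fix a large integer $t$. Let $f'_l=f_l+g_l$ be the truncation of $f_l$ modulo $(x)^t$, which is a nonzero homogeneous polynomial. Put $m=\lceil Nn/t\rceil$, so that $g_l^m=0$ in $\Lambda_n$. In $\Lambda_n$ we have
$$(f_l')^{a_l+m}=f_l^{a_l}u_l,\qquad u_l=\sum_{q<m}\binom{a_l+m}{q}f_l^{m-q}g_l^q .$$
The identity $(1+X)^{a_l+m}(1+X)^{-a_l-m}=1$ shows that
$$u_l\sum_{q<m}\binom{-a_l-m}{q}f_l^{m-q}g_l^q=f_l^{2m}.$$
Thus $e_A\mapsto\prod_{l\in A}u_l\,e_A$ is a degree preserving chain map $K((f')^{a+m};\Lambda_n)\to K(f^a;\Lambda_n)$. Its kernel and cokernel have equal dimension, at most $2^r\dim_k\Lambda_n/(f_1\cdots f_r)^{2m}\Lambda_n$. By \eqref{coker} this is $O(mn^{N-1})$, with a constant independent of $t$.

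Step 1 applies to $(f')^{a+m}$, because $(a_l+m)/n\to\alpha_l+N/t$. So the upper and lower limits of $\Phi(n,a(n))$ differ by $O(1/t)$. Let $t\to\infty$.

\emph{Step 3: the image of $c^b$.}
With $\gamma=b\deg c$, there are degree preserving exact sequences
\begin{gather*}
0\to V_j/c^bV_j\to H_j(f^a,c^b;\Lambda_n)\to(0:_{V_{j-1}}c^b)(-\gamma)\to0,\\
0\to(0:_{V_{j-1}}c^b)(-\gamma)\to V_{j-1}(-\gamma)\to V_{j-1}\to V_{j-1}/c^bV_{j-1}\to0 .
\end{gather*}
Up to an error $o(n^N)$, the shift by $\gamma$ amounts to translating the weight by $\lim\gamma/n$. Step 2, applied to $f$ and to $(f,c)$, shows by induction on $j$ that $\|V_j/c^bV_j\|_n/n^N$ converges. Hence so does $\|c^bV_j\|_n/n^N$.
\end{proof}

Now let $P\subset\nn$ be a homogeneous prime of height $g\ge1$. Put $B=S/P$ and $D=\dim B=N-g$, and denote residues modulo $P$ by a bar. The Jacobian criterion in characteristic zero \cite[\S30]{M} says that the matrix $(\partial f/\partial v_l)_{f\in P}$ has rank $g$ modulo $P$. So there are homogeneous $f_1,\dots,f_g\in P$ whose Jacobian determinant with respect to some $g$ of the variables is not in $P$. They form a regular system of parameters of $S_P$. Choose a homogeneous element $c\notin P$ such that
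\begin{itemize}
\item $c$ is divisible by this determinant and by every variable not in $P$;
\item $c$ annihilates $P/(f)$, and $H_l(f;S)$ for all $l>0$.
\end{itemize}

Inverting the Jacobian matrix gives homogeneous derivations $\partial_1,\dots,\partial_g$ of $S_c$ with $\partial_lf_q=\delta_{lq}$. They commute, since a commutator is a combination of the $g$ chosen partial derivatives that kills every $f_q$. They satisfy $\partial_l(c^{-m}S)\subset c^{-m-2}S$.

For $a\ge1$, let $\alpha$ and $\beta$ range over $\{0,\dots,a-1\}^g$, and let $T_l$ be a variable of degree $\deg f_l$. Taylor expansion is the graded ring homomorphism
$$\tau:S_c\to B_c[T_1,\dots,T_g]/(T^a),\qquad\tau(w)=\sum_\alpha\overline{\partial^\alpha w}\;T^\alpha/\alpha! .$$
It sends $f_l$ to $T_l$. It sends $S$ into the subring
$$W_a=\bigoplus_\alpha B\cdot\bar c^{\,-3|\alpha|}T^\alpha .$$
We view $W_a$ as an $S$-module through $\tau$. It has a filtration whose quotients are $a^g$ shifts of $B$.

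\begin{lemma}\label{taylor}
Let $n\ge ga$, $b=5g(g+2)a$ and $V_j=H_j(f^a;\Lambda_n)$. The kernel of $\tau:S/(f^a)\to W_a$ is killed by $c^{ga}$, and
\begin{align}
\|H_j(v^n;W_a)\|_n&=a^g\|H_j(v^n;B)\|_n+O(a^{g+1}n^{D-1}),\label{tay1}\\
\|c^bV_j\|_n&=a^g\|H_j(v^n;B)\|_n+O(a^{g+1}n^{D-1}),\label{tay2}
\end{align}
with constants independent of $a$ and $n$.
\end{lemma}

\begin{proof}
If $w$ is homogeneous and divides $c$, then $\partial^\alpha w/w\in c^{-3|\alpha|}S$ for $\alpha\ne0$. Hence $\tau(w)$ is $\bar w$ times a unit of degree zero in $W_a$. This applies to $c$ and to each variable not in $P$. If $v_l\in P$, then $\tau(v_l)$ has no constant term, so $\tau(v_l)^n=0=\bar v_l^{\,n}$. Consequently
$$U_j:=H_j(v^n;W_a)\cong H_j(v^n;B)\otimes_BW_a$$
as graded $W_a$-modules, where on the right $B$ is the subring of constants. The right side is a sum of $a^g$ copies of $H_j(v^n;B)$, with shifts of size $O(a)$. With Lemma \ref{size}, this gives \eqref{tay1} and $\dim_kU_j=O(a^gn^D)$. Since $H_j(v^n;B)/cH_j(v^n;B)$ embeds in $H_j(v^n;B/cB)$, it also gives
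\begin{equation}\label{modc}
\dim_kU_j/c^{2b}U_j\le2b\dim_kU_j/cU_j=O(a^{g+1}n^{D-1}).
\end{equation}

Consider the composite $K(f^a;S)\to S/(f^a)\to W_a$. We claim that $c^{5ga}$ kills the homology of its cone. There are three kinds of homology to check.

(i) We have $H_l(f^a;S)=\tor_l^{k[T]}(k[T]/(T^a),S)$, where $T_q$ acts on $S$ as $f_q$. The powers of $(T)$ filter $k[T]/(T^a)$ in at most $ga$ steps, and each quotient is a sum of copies of $k$. So $c^{ga}$ kills $H_l(f^a;S)$ for $l>0$.

(ii) Suppose $\tau(w)=0$ and $w\equiv\sum_{|\alpha|=l}w_\alpha f^\alpha$ modulo $(f^a)$. The terms of order $l$ in $\tau(w)$ show that every $w_\alpha$ lies in $P$. Hence $cw\in(f)^{l+1}+(f^a)$. Starting with $l=0$ and iterating, we get $c^{ga}w\in(f^a)$.

(iii) For $w\in S_c$ put $\sigma(w)=\sum_\alpha(-f)^\alpha\partial^\alpha w/\alpha!$. The binomial theorem gives $\tau(\sigma(w))=\bar w$. For $w\in S$ we therefore have
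$$\bar w\,\bar c^{\,-3|\beta|}T^\beta=\tau\bigl(\sigma(wc^{-3|\beta|})f^\beta\bigr)\in\tau(c^{-5ga}S).$$
So $c^{5ga}$ kills $W_a/\tau(S)$, and the claim is proved.

The cone has homology only in degrees $0,\dots,g+1$. Thus $c^b$ kills the homology of its tensor product with $K(v^n;S)$. It follows that $c^b$ kills the kernel and cokernel of the induced map $\theta:V_j\to U_j$. Hence $c^bV_j$ is a quotient of $\theta(V_j)(-b\deg c)$, while $\theta(c^bV_j)\supset c^{2b}U_j$. So
$$\|c^{2b}U_j\|_n\le\|c^bV_j\|_n\le\|U_j(-b\deg c)\|_n .$$
Both outer terms equal $\|U_j\|_n+O(a^{g+1}n^{D-1})$, by \eqref{modc} and the bound on $\dim_kU_j$. Now \eqref{tay2} follows from \eqref{tay1}.
\end{proof}

\begin{theorem}\label{koszul}
Let $M$ be a finitely generated graded $S$-module of dimension $\le D$. For every $j$ and every weight, $\|H_j(v^n;M)\|_n/n^D$ converges.
\end{theorem}

\begin{proof}
First let $M=B=S/P$ have dimension $D$. If $P=0$, apply Lemma \ref{regular} with $r=0$. Otherwise fix an integer $L\ge g$ and take $a=\lfloor n/L\rfloor$ in \eqref{tay2}. This gives
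$$\frac{\|H_j(v^n;B)\|_n}{n^D}=\Bigl(\frac na\Bigr)^g\,\frac{\|c^bV_j\|_n}{n^N}+O(1/L).$$
The first term on the right converges by Lemma \ref{regular}. Since $L$ is arbitrary, the left side converges.

For general $M$, it is now enough to prove
\begin{equation}\label{assoc}
\|H_j(v^n;M)\|_n=\sum_P\lambda(M_P)\,\|H_j(v^n;S/P)\|_n+O(n^{D-1}),
\end{equation}
where $P\subset\nn$ runs over the primes of dimension $D$ in the support of $M$. These are homogeneous. The inequality $\le$ holds for every $M$, by a graded prime filtration and Lemma \ref{size}. Call $M$ \emph{good} if \eqref{assoc} holds.

Shifts and direct sums of good modules are good. In a short exact sequence, the left side of \eqref{assoc} is subadditive and the sum on the right is additive. Together with the inequality $\le$, this shows that submodules and quotients of good modules are good. For fixed $a$, the module $W_a$ is good by \eqref{tay1}.

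Let $M^P$ be the image of $M$ in $M_P$. If $P=0$, then $M^P$ is a quotient of a free module, so it is good. If $P\ne0$, then $(f^a)$ kills $M^P$ for large $a$, and $c$ is a nonzerodivisor on $M^P$. By Lemma \ref{taylor}, the kernel of $\tau:S\to W_a$ kills $M^P$. So $M^P$ is a quotient of a sum of shifts of $\tau(S)\subset W_a$, and again it is good. Finally, the kernel and cokernel of $M\to\bigoplus_PM^P$ have dimension $<D$. By Lemma \ref{size}, $M$ is good.
\end{proof}

\noindent\emph{Proof of Theorem \ref{naive}.}
We may assume $R$ is complete, with coefficient field $k$. It is a finite module over $k[[v_1,\dots,v_N]]$, with $v_l$ acting as $z_l$. Apply Theorem \ref{koszul} with the trivial grading and $\psi=1$. \qed

\medskip
The next lemma supplies the linear bound in Theorem \ref{bounded}. The rewriting procedure in its proof is the one used for marked bases over stable ideals \cite{BCLR}; what we need is that it terminates after $O(n)$ rounds.

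\begin{lemma}\label{linear}
Let $Q$ be a Noetherian domain and $\pp$ a nonmaximal prime. Let $K$ be a finitely generated graded $Q[y_1,\dots,y_r]$-module, where $\deg y_l=1$. Suppose $(K_n)_\pp$ is free over $Q_\pp$ for $n\gg0$. Then there is $g\notin\pp$ such that $g^n\ext^q_Q(K_n,Q)=0$ for all $q\ge1$ and $n\gg0$.
\end{lemma}

\begin{proof}
After truncating and shifting, $K$ is generated by elements $e_1,\dots,e_t$ of degree $0$. Let $\kappa$ be the residue field of $\pp$. The submodules generated by $e_1,\dots,e_l$ filter $K\otimes\kappa$, with cyclic quotients $\kappa[y]/\mathfrak a_l$.

Since $Q/\pp$ is infinite, we can choose linear forms $y'_1,\dots,y'_r$ over $Q$ that are generic coordinates for all the $\mathfrak a_l$. Their determinant $\delta$ is not in $\pp$. Take a monomial order with $y_1'<\dots<y'_r$. The initial ideals $J_l$ of the $\mathfrak a_l$ are Borel fixed \cite[\S15.9]{E}. Call $\mu e_l$ \emph{standard} if $\mu$ is a monomial in $y'$ not lying in $J_l$. The standard monomials form a basis of $K\otimes\kappa$.

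For large $n_0\ge1$, the truncations $(J_l)_{\ge n_0}$ are stable \cite[Proposition 10]{ERT}. This means that they are closed under replacing the smallest variable of a monomial by a larger variable. Write a monomial of degree $n\ge n_0$ as $\mu=\mu^-\mu^+$, where $\mu^+$ is the product of its $n_0$ largest variables, counted with multiplicity. By stability, $\mu\in J_l$ if and only if $\mu^+\in J_l$. Put $\omega(y'_l)=l$ and extend $\omega$ additively to monomials. Then $\mu^-$ is the unique divisor of $\mu$ of degree $n-n_0$ that minimizes $\omega$.

Let $E_n\subset K_n$ be the $Q$-span of the standard monomials of degree $n$. By Nakayama's lemma, $g_0K_{n_0}\subset E_{n_0}$ for some $g_0\notin\pp$. We claim that
$$g_0^{\,\omega(\mu^-)+1}\mu e_l\in E_n .$$
Indeed, $g_0\mu e_l=\mu^-(g_0\mu^+e_l)$ is a combination of elements $\mu^-\nu e_{l'}$, with $\nu e_{l'}$ standard of degree $n_0$. If $(\mu^-\nu)^-=\mu^-$, such an element is standard. If not, $\omega((\mu^-\nu)^-)<\omega(\mu^-)$. The claim follows by induction on $\omega(\mu^-)$.

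Now $\omega(\mu^-)+1\le rn$, and $\delta^nK_n$ lies in the span of the elements $\mu e_l$. So $g^n$ kills $K_n/E_n$, where $g=\delta g_0^r$. For $n\gg0$ the standard monomials form a basis of $(K_n)_\pp$, so $E_n$ is free over the domain $Q$. Hence $\ext^q_Q(K_n,Q)$ is a quotient of $\ext^q_Q(K_n/E_n,Q)$ for $q\ge1$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{bounded}.}
We may assume that $I\ne R$ and that $R$ is complete. Write $R$ as a quotient of a complete regular local ring $Q$ of dimension $e\ge i+2$, with regular parameters $x=x_1,\dots,x_e$. Let $J\subset Q$ be the preimage of $I$, and put $\sigma=e-i-1\ge1$. By local duality, \eqref{fin} says that for $n\gg0$ the module $(R/I^n)_\pp$ has projective dimension $\le\sigma$ over $Q_\pp$, for every nonmaximal prime $\pp$.

Fix such a prime $\pp$. We find $g\notin\pp$ with
\begin{equation}\label{kill}
g^n\ext^q_Q(R/I^n,Q)=0\quad\text{for $q>\sigma$ and $n\gg0$.}
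\end{equation}
If $J\not\subset\pp$, any $g\in J\setminus\pp$ will do. Suppose $J\subset\pp$, and let $\kappa$ be the residue field of $\pp$. Compute $\tor^{Q_\pp}(R_\pp,\kappa)$ by the Koszul complex on regular parameters of $Q_\pp$, and let $Z$ be its module of cycles. By the Artin--Rees lemma, for $n\gg0$ a cycle with coefficients in $I^n_\pp$ lies in $\pp Z$, and is therefore a boundary. So the maps $\tor_q(I^n_\pp,\kappa)\to\tor_q(R_\pp,\kappa)$ vanish. The long exact sequence now shows that $R_\pp$ has projective dimension $\le\sigma$, and $I^n_\pp$ has projective dimension $\le\sigma-1$.

Let $K$ be a $(\sigma-1)$-st graded syzygy of $\bigoplus_nI^n$ over a polynomial ring $Q[y_1,\dots,y_r]$. Lemma \ref{linear} applies to $K$, and $\ext^{q-1}_Q(I^n,Q)=\ext_Q^{q-\sigma}(K_n,Q)$ for $q>\sigma$. For the same $q$ we have $\ext^q_Q(R,Q)_\pp=0$. Thus \eqref{kill} follows from the exact sequence
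$$\ext^{q-1}_Q(I^n,Q)\to\ext^q_Q(R/I^n,Q)\to\ext^q_Q(R,Q).$$
Finitely many of these elements $g$ generate an ideal containing a power of $(x)$. By duality, there is $c \geq 1$ with $\mm^{cn}H^j_\mm(R/I^n)=0$ for $j\le i$ and $n\gg0$.

Let $Y=\tau_{\le i}\mathbf R\Gamma_\mm(R/I^n)$, and let $m\ge(i+1)cn$. Since $Y$ has at most $i+1$ nonzero cohomology modules, each $x_l^m$ acts as zero on $Y$ in the derived category of $Q$. Taking cones one at a time, we see that the Koszul cochain complex of $x^m$ on $Y$ is isomorphic to $\bigoplus_qY[-q]^{\oplus\binom eq}$. In degrees $\le i$, its cohomology is the Koszul cohomology of $R/I^n$. Hence
\begin{equation}\label{triangular}
\lambda(H_{e-l}(x^m;R/I^n))=\sum_{j=0}^l\binom e{l-j}\lambda(H^j_\mm(R/I^n))\qquad(0\le l\le i).
\end{equation}

Let $G$ be any finitely generated nonnegatively graded $Q[y]$-module. In degrees $<m$, adjoining $y^m$ does not change a Koszul complex on $G$. So Lemma \ref{size} gives
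\begin{equation}\label{sumG}
\sum_{l<m}h(x^m;G_l)\le h(x^m,y^m;G)=O(m^{\dim G}).
\end{equation}
Take $G=\bigoplus_lI^l/I^{l+1}$, which has dimension $d$, and $m=(i+1)cn$. We get $h(x^m;R/I^n)=O(n^d)$. The theorem follows from \eqref{triangular}. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{main}.}
Keep the notation of the preceding proof, now with $Q=k[[x]]$. Fix an integer $c'\ge\max\{2,(i+1)c\}$, and put
$$m=c'n,\qquad\beta(m,l)=\lambda(H_j(x^m;R/I^l)).$$
The system \eqref{triangular} is unitriangular. So it suffices to show that $\beta(m,n)/m^d$ converges for every $j$.

We first show that there is $l_0$ such that
\begin{equation}\label{lip}
|\beta(m,l+1)-\beta(m,l)|\le h(x^m;I^l/I^{l+1})=O(m^{d-1})\qquad(l_0\le l<m).
\end{equation}
The inequality comes from the long exact sequence. For the estimate, a graded prime filtration of $\bigoplus I^l/I^{l+1}$ reduces us to bounding $h(x^m;G_l)$ for a domain $G=Q[y]/P$ of dimension $\le d$. If every $y_q$ lies in $P$, then $G_l=0$ for $l>0$. If $y_q\notin P$, then $G_l$ has a filtration with quotients $(G/y_qG)_{l'}$, for $0\le l'\le l$. Now apply \eqref{sumG} to $G/y_qG$, which has dimension $\le d-1$.

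Next let $S=Q[y,u]$, with $\deg y_q=1$ and $\deg u=-1$. The extended Rees algebra $\mathcal R=R[It,t^{-1}]$ is a cyclic graded $S$-module of dimension $d+1$, on which $u$ acts as the nonzerodivisor $t^{-1}$. The component of $\mathcal R/u^m\mathcal R$ of degree $l-m$ is $R/I^l$ for $0<l\le m$, and is zero for $l\le0$. In degrees $\le0$, the Koszul terms involving $y^m$ therefore vanish. We obtain
$$H_j(x^m,y^m,u^m;\mathcal R)_{l-m}=H_j(x^m;R/I^l)\qquad(0<l\le m).$$

Choose a weight $\psi$ with integral $1$, supported within a small distance $\epsilon$ of $1/c'-1$. By Theorem \ref{koszul}, the sequence
$$\frac1{m^{d+1}}\sum_l\psi\Bigl(\frac{l-m}m\Bigr)\beta(m,l)$$
converges. By \eqref{lip}, it differs from $\beta(m,n)/m^d$ by $O(\epsilon)+o(1)$, where the constant in $O(\epsilon)$ does not depend on $\psi$. Letting $\epsilon\to0$ completes the proof. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{linebundle}.}
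We use a standard estimate, valid in any characteristic. For fixed line bundles $A,B$ and $|a|,|b|=O(n)$,
\begin{equation}\label{geomlip}
\begin{gathered}
h^i(X,\FF\otimes A^a\otimes B^b)\text{ is }O(n^d),\text{ and it changes}\\
\text{by $O(n^{d-1})$ when $a$ or $b$ changes by $1$.}
\end{gathered}
\end{equation}
To see this, write $A$ and $B$ as differences of effective divisors avoiding the associated points of $\FF$, and use induction on the dimension of the support.

Now write $\LL=A\otimes B^{-1}$ with $A$ and $B$ very ample. Let $y$ and $y'=y'_0,\dots,y'_r$ be bases of their spaces of sections. The module
$$M=\bigoplus_{a,b\ge0}H^0(X,\FF\otimes A^a\otimes B^b)$$
is finitely generated over the bigraded polynomial ring $k[y,y']$, and has dimension $\le d+2$.

Put $m=2n$, and let $(a,b)$ be within distance $n/2$ of $(n,-n)$. Consider the component of bidegree $(a,b+(r+1)m)$ of $K(y^m,(y')^m;M)$. Since $a<m$, the terms involving $y^m$ vanish. Since $b<0$, so does the last term of the Koszul complex on $(y')^m$. What remains is the complex of global sections of the Koszul resolution
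$$0\to\mathcal G\to(\mathcal G\otimes B^m)^{\oplus(r+1)}\to\cdots\to\mathcal G\otimes B^{(r+1)m}\to0,\qquad\mathcal G=\FF\otimes A^a\otimes B^b,$$
with the term $\mathcal G$ omitted. For $n\gg0$ the other terms have no higher cohomology. Hence
$$H^i(X,\FF\otimes A^a\otimes B^b)=H_{r-i}(y^m,(y')^m;M)_{(a,\,b+(r+1)m)} .$$
Apply Theorem \ref{koszul} with weights of integral $1$ concentrated near $(\frac12,r+\frac12)$. As in the preceding proof, \eqref{geomlip} turns convergence of these averages into convergence of $h^i(X,\FF\otimes\LL^n)/n^d$. \qed

\begin{remark}\label{truncated}
Let $I\ne0$ be a homogeneous ideal of $R=k[x_1,\dots,x_d]$, and let $1\le i\le d-2$. Let $X$ be the blowup of $\PP^{d-1}$ along $I$. Let $\MM$ be the pullback of $\OO(1)$, and let $\LL=I\OO_X$. For $n\gg0$ we have
$$H^i_\mm(R/I^n)_e=H^i(X,\MM^e\otimes\LL^n).$$
This vanishes for $e\ge Cn$, because the regularity of $I^n$ grows linearly \cite{CHT}.

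Suppose the conclusion of Theorem \ref{linebundle} holds on $X$. By \eqref{geomlip}, the functions $t\mapsto h^i(X,\MM^{\lfloor tn\rfloor}\otimes\LL^n)/n^{d-1}$ then converge for rational $t$, and hence uniformly on bounded intervals. Summing over $e$ shows that
$$\lim_{n\to\infty}\frac{\lambda(H^i_\mm(R/I^n)_{\ge-\alpha n})}{n^d}$$
exists for every $\alpha$. In characteristic zero this limit therefore exists with no finiteness hypothesis. Finiteness of the corresponding upper limit is \cite[Theorem C]{DM1}.
\end{remark}

\section{Oscillating and unbounded asymptotic behavior}

We now construct the examples of Theorems \ref{charp} and \ref{unbounded}. The first is built from the colength function studied by Han and Monsky \cite{HM}. It was observed by Gessel and Monsky that such colengths can oscillate; see \cite{BLM}.

\medskip
\noindent\emph{Proof of Theorem \ref{charp}.}
Put $R_0=k[z_1,z_2]$ and $(\ell_1,\ell_2,\ell_3)=(z_1,z_2,z_1+z_2)$, and let
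$$\delta(a,b,c)=\lambda(R_0/(\ell_1^a,\ell_2^b,\ell_3^c)).$$
We first show that $H^0_\mm(R/I^n)=0$ and
\begin{equation}\label{cube}
\lambda(H^1_\mm(R/I^n))=\sum_{1\le a,b,c\le n}\delta(a,b,c).
\end{equation}

The ideal $I^n$ is the tensor product over $R_0$ of the free $R_0$-modules $M_l=(\ell_l,q_l)^n\subset R_0[q_l]$. Consider the \v Cech complex $M_l\to M_l[q_l^{-1}]$ in $q_l$-degree $b_l$. It is exact for $b_l\ge n$. It is multiplication by $\ell_l^{n-b_l}$ on $R_0$ for $0\le b_l<n$. It is $0\to R_0$ for $b_l<0$.

So the \v Cech complex of $I^n$ on $q_1,q_2,q_3$ is exact in multidegree $(b_1,b_2,b_3)$ unless all $b_l<n$. In that case it is the Koszul complex on those $\ell_l^{n-b_l}$ for which $b_l\ge0$, with $H_j$ placed in cohomological degree $3-j$. Now apply $\mathbf R\Gamma_{(z_1,z_2)}$. A sequence of at most two of the elements is regular, so it contributes only in degrees $\ge3$. For three elements, only $H_0$ and $H_1$ are nonzero. They have the same finite length, because the Euler characteristic of a Koszul complex on three elements over $R_0$ is zero. Since $H^j_\mm(R/I^n)=H^{j+1}_\mm(I^n)$ for $j\le1$, both assertions follow.

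Put
$$\Delta(a,b,c)=\min\{ab,bc,ca\}-\delta(a,b,c)\ge0,\qquad\Sigma(n)=\sum_{1\le a,b,c\le n}\Delta(a,b,c).$$
The sum of the minima, divided by $n^5$, is a convergent Riemann sum. So we must show that $\Sigma(n)/n^5$ does not converge. Let $q$ denote a power of $p$. The function $\Delta$ has the following properties.
\begin{enumerate}
\item Increasing one argument by $1$ changes $\Delta$ by at most $\max\{a,b,c\}$.
\item $\Delta(qa,qb,qc)=q^2\Delta(a,b,c)$, by flatness of Frobenius.
\item $\Delta(p+1,p+1,p+1)>0$, since $(z_1+z_2)^{p+1}$ contains the monomial $z_1^pz_2$.
\item $\Delta(a,b,c)=0$ if $\max\{a,b,c\}=q$, since each $\ell_l^q$ is a linear combination of the other two.
\end{enumerate}
By (1)--(3), $\Delta\ge q^2/2$ on a cube around $q(p+1)(1,1,1)$ whose side is proportional to $q$. Hence $\liminf\Sigma(n)/n^5>0$.

Let $0<\eta<1$. By (1) and (4), $\Delta=O(\eta q^2)$ at the $O(\eta q^3)$ points with $q<\max\{a,b,c\}\le(1+\eta)q$. Thus
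$$\Sigma(\lfloor(1+\eta)q\rfloor)-\Sigma(q)=O(\eta^2q^5).$$
If $\Sigma(n)/n^5$ had a limit $\xi$, we would get $((1+\eta)^5-1)\xi=O(\eta^2)$. Letting $\eta\to0$ would give $\xi=0$, a contradiction. \qed

\medskip
The modules $H^1_\mm(R/I^n)$ in this example lie in nonnegative degrees. By Remark \ref{truncated}, the blowup $X$ of $\PP^4$ along $I$ therefore carries a line bundle $\mathcal N$ for which $h^1(X,\mathcal N^n)/n^4$ does not converge.

We turn to the second example. Let $t=d-6\ge3$, let $E$ be a complex elliptic curve with origin $o$, and let
$$Y=(E\times\PP^t)\times(E\times\PP^1).$$
Let $H$ and $A$ be the pullbacks of $\OO_E(2o)\boxtimes\OO(1)$ from the first and second bracket. Let $\mathcal P$ be the pullback of the Poincar\'e bundle $\OO(\Delta_E-E\times o-o\times E)$ from $E\times E$, where $\Delta_E$ is the diagonal. Put
$$L(\mu,\nu,a)=H^\mu\otimes A^\nu\otimes\mathcal P^a .$$

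\begin{lemma}\label{facts}
Let $a\ge1$ and $L=L(\mu,\nu,a)$.
\begin{enumerate}
\item If $\mu,\nu\ge a$, then $L$ is ample and has no higher cohomology.
\item $H^{t+2}(Y,L)=0$ unless $\mu,\nu<0$ and $4\mu\nu\le a^2$.
\item $H^{t+3}(Y,L)=0$ if $\nu\ge0$.
\item $h^{t+2}(Y,L(-u,-2,a))=(a^2-8u)\binom{u-1}t$ if $0<8u<a^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The factor of $L$ on the abelian surface $E\times E$ has Euler characteristic $\chi=4\mu\nu-a^2$. If $\chi<0$, it has only $H^1$. If $\chi>0$, it is ample with only $H^0$ when $\mu>0$, and it has only $H^2$ when $\mu<0$. The other factors are $\OO_{\PP^t}(\mu)$ and $\OO_{\PP^1}(\nu)$.

The K\"unneth formula gives (1) and (4). It also shows that the cohomology of $L$ lies in degrees $\le3$ if $\mu\ge0$, in degree $t+1$ if $\mu<0\le\nu$, and in degree $t+3$ if $\mu,\nu<0$ and $\chi>0$. This proves (2) and (3).
\end{proof}

\noindent\emph{Proof of Theorem \ref{unbounded}.}
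For $a\ge0$ let
$$\cS^{(a)}=\bigoplus_{\mu,\nu\ge a}H^0(Y,L(\mu,\nu,a)),$$
bigraded by $(\mu,\nu)$. The bundles $H$, $A$ and $L(1,1,1)$ are semiample, so the domain $\bigoplus_a\cS^{(a)}$ is a finitely generated $\CC$-algebra. Choose $a_0\ge1$ such that $(\cS^{(a_0)})^n=\cS^{(a_0n)}$ for all $n\ge1$.

Choose sections $x_0,\dots,x_{t+1}$ of $H$ with no common zero, and sections $y_0,y_1,y_2$ of $A$ with no common zero. They define a finite surjection $Y\to\PP^{t+1}\times\PP^2$. Let $Z$ be the total space of $H^{-1}\oplus A^{-1}$. It is proper over $\spec\CC[x,y]$, and the preimage of the origin is the zero section. So each $\cS^{(a)}$ is a finite $\CC[x,y]$-module.

For $a\ge1$, the pullback of $L(a,a,a)$ to $Z$ has sections $\cS^{(a)}$, and it has no higher cohomology by Lemma \ref{facts}(1). Taking cohomology with supports in the zero section gives
\begin{equation}\label{lc}
H^q_{(x,y)}(\cS^{(a)})=\bigoplus_{\mu,\nu<a}H^{q-2}(Y,L(\mu,\nu,a)).
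\end{equation}

We transfer these modules to a polynomial ring. Take a primitive element for the function field of $Y$ over that of $\PP^{t+1}\times\PP^2$, and clear its denominator by a bihomogeneous element of $\CC[x,y]$. This gives a bihomogeneous element $\bar w\in\cS^{(0)}$ of positive degree such that $\bar R=\CC[x,y,\bar w]$ has the same fraction field as $\cS^{(0)}$. Then $\bar R=R/(f)$, where $R=\CC[x,y,w]$ is a bigraded polynomial ring in $d$ variables, and $f$ is bihomogeneous of bidegree $(f_1,f_2)$, say. Let $\mm=(x,y,w)$. Since $\bar R$ is finite over $\CC[x,y]$, formula \eqref{lc} computes $H^q_\mm(\cS^{(a)})$.

Multiply a nonzero section of $L(l,l,-a_0)$, for $l\gg0$, by a nonzero bihomogeneous element of the conductor of $\bar R\subset\cS^{(0)}$. We obtain a nonzero section $\theta$ of some $L(l_1,l_2,-a_0)$, with $l_1,l_2>0$, such that $\theta\cS^{(a_0)}$ is a proper ideal of $\bar R$. Let $K\subset R$ be its preimage.

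By the Artin--Rees lemma there is $\rho$ with $K^m\cap(f)\subset fK^{m-\rho}$ for $m\ge\rho$. Choose $r\ge\rho$ with $rl_2\ge f_2+2$, and set
$$I=(f)+K^r .$$
We have $I^n=fI^{n-1}+K^{rn}$ and $K^{rn}\cap(f)\subset fK^{r(n-1)}$. Hence $I^n\cap(f)=fI^{n-1}$, and there are exact sequences
\begin{equation}\label{layers}
0\to fI^{n-1}\to I^n\to\theta^{rn}\cS^{(a_0rn)}\to0\qquad(n\ge1).
\end{equation}
So $I^n$ has a filtration with quotients $f^nR$ and $f^{n-l}\theta^{rl}\cS^{(a_0rl)}$, for $1\le l\le n$. The first of these has local cohomology only in degree $d=t+6$. By \eqref{lc} and Lemma \ref{facts}(2), $H^{t+4}_\mm$ of each of the others has finite length. Therefore
$$H^{d-3}_\mm(R/I^n)=H^{t+4}_\mm(I^n)$$
has finite length for every $n$.

Now restrict to the components whose second degree is $rnl_2-2$. In the $l$-th quotient they correspond to
$$\nu=(n-l)(rl_2-f_2)-2 .$$
This is $-2$ for $l=n$, and is nonnegative for $l<n$. By Lemma \ref{facts}(3), $H^{t+5}_\mm(fI^{n-1})$ vanishes in these degrees. So, in these degrees, $H^{t+4}_\mm(I^n)$ maps onto $H^{t+4}_\mm$ of the last term of \eqref{layers}. With $a=a_0rn$, Lemma \ref{facts}(4) gives
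$$\lambda(H^{d-3}_\mm(R/I^n))\ge\sum_{0<u<a^2/8}(a^2-8u)\binom{u-1}t\ge\varepsilon n^{2t+4}=\varepsilon n^{2d-8}$$
for some $\varepsilon>0$ and all $n\gg0$.

It remains to make the grading standard. Let $e$ be the total degree of $w$, and substitute $w=(w')^e$ for a new variable $w'$ of degree $1$. The standard graded ring $\CC[x,y,w']$ is free of rank $e$ over $R$. The extension of $I$ to it is homogeneous, and all the lengths above are multiplied by $e$. \qed

\end{document}
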